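\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{KPZ fluctuation of interfaces in the Ising--Kac model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Kardar--Parisi--Zhang equation from the Glauber dynamics of a two-dimensional Ising model. The interaction is of Kac type, with a range of $N$ lattice sites. The temperature is fixed and subcritical, and a fixed external field makes the stable phase invade the metastable one. No restriction is placed on the spin configurations.

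We show that, over lengths of $N^2$ interaction ranges and times of order $N^4$, the zero line of the local magnetization converges to the Cole--Hopf solution of the KPZ equation on the circle. Across this line the magnetization keeps the shape of the traveling front. The coefficients of the limit are computed from the front and the zero modes of its linearization.
\end{abstract}

\maketitle

\section{Introduction}

Take Ising spins on the planar lattice of mesh $\ep=1/N$, interacting through a Kac potential of range one. Informally, each spin is resampled at rate one according to the average of the $O(N^2)$ spins around it and an external field $b>0$. At low temperature, and for $b$ below the spinodal value, there is a stable phase and a metastable one. When they are put in contact, the first grows into the second.

As $\ep\downarrow0$ the magnetization follows a nonlocal bistable equation \cite{DOPT}, which has a planar traveling front $\phi(x-ct)$ \cite{EM,DGP,Chen}. Our aim is to describe the random displacement of this front over times so long that it is comparable to the width of the front and is no longer Gaussian.

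Kardar, Parisi and Zhang \cite{KPZ} proposed that a growing interface is governed by
\begin{equation}\label{kpz}
\partial_tH=\nu\,\partial_\theta^2H+\frac c2\,(\partial_\theta H)^2+\sqrt\varpi\,\xi ,
\end{equation}
with $\xi$ a space-time white noise. The stable--metastable interface of the kinetic Ising model is a basic physical example; see \cite{Spohn}. Equation \eqref{kpz} has been derived from weakly asymmetric particle systems \cite{BG,DT,GJ}, from continuum growth equations \cite{HQ}, and from discrete growth rules with small noise \cite{AC}. All these models are one-dimensional: the height function, or its gradient, is a Markov process from the outset. In a spin system the interface has to be extracted from the bulk, and is coupled to the fluctuations of both phases. For Ising--Kac dynamics one knows deterministic interface motions \cite{DOPT,KS} and, near the critical point, the limit of the bulk fluctuations \cite{MW}. To our knowledge, \eqref{kpz} has not been derived from a kinetic Ising model, or from any other bistable dynamics in the plane.

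We start from an idea of Funaki, Landim and Sethuraman \cite{FLS}, who treat an immobile interface in Glauber--Kawasaki dynamics. They linearize around the transition layer and write the fluctuation field in mild form. Only the translation mode of the linearized operator survives, so the field reduces to a martingale tested against this mode. In two dimensions their limit is the derivative of the layer times a solution of the additive stochastic heat equation. Projections on the translation mode were used for one-dimensional stochastic equations in \cite{Funaki,BDP}, and for deterministic planar fronts in \cite{Kap}.

To describe the result, let $h(t,y)$ be the point at which the local magnetization changes sign on the horizontal line of ordinate $y$. The projection gives $h$ a diffusivity $\nu$ and a noise of size $\ep$. A front of slope $u$ has horizontal speed $c\sqrt{1+u^2}$, which adds the term $(c/2)(\partial_yh)^2$. The three effects balance when $y\sim\ep^{-2}$ and $t\sim\ep^{-4}$. Theorem \ref{mt1} states that
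\[
h(\ep^{-4}t,\ep^{-2}\theta)-c_\ep\,\ep^{-4}t
\]
converges to the solution of \eqref{kpz}, for suitable speeds $c_\ep=c+O(\ep^2)$. Theorem \ref{mt2} states that the layer keeps its shape during the whole evolution.

The local deviation from the front has size $\ep$, while the drift must be known up to $o(\ep^4)$. The linear projection is therefore insufficient, and we extend it to fourth order. We construct a functional $Z$ of the spins, close to $e^{\lambda (h-c_\ep t)}$, whose drift is $\nu\partial_y^2Z$ up to negligible terms. At each order the correction solves a Poisson equation for a tensor power of the linearized operator. The only possible obstruction lies in the translation mode at low transverse frequency. At orders one and three it is removed by the choice of $\nu$ and by reflection symmetry. At order two, evaluation on tilted fronts shows that it vanishes for $\lambda=c/2\nu$. Terms of order four average to a constant. The mild form for $Z$ then gives both the convergence and the regularity of $h$ on which the expansion rests.

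Approximate Cole--Hopf transforms were used for height functions in \cite{DT,AC}, and the small noise regime of \cite{AC} is the closest to ours. Adding correctors to a test function is a classical device of homogenization. The new point is to carry this out for functionals of the bulk. The proof uses neither an invariant measure nor the entropy estimates of \cite{FLS}. It does require the range of the interaction to diverge and the transverse direction to be periodic. It says nothing about the nearest-neighbor model.

Section \ref{sec2} contains the notation and the results. In Section \ref{sec3} we expand the generator on a class of local functionals, and in Section \ref{sec4} we construct $Z$. Section \ref{sec5} proves the stability of the front, and Section \ref{sec6} identifies the limit. The Appendix treats the linearized equation.

\section{Notation and results}\label{sec2}

Let $\ep=1/N$, $N\in\mathbb N$, and $\Lambda_\ep=\ep\Z\times(\ep\Z/\ep^{-2}\Z)$. Points of $\R^2$ are written $r=(x,y)$. We identify a configuration $\sigma\in\{-1,1\}^{\Lambda_\ep}$ with the signed measure $\ep^2\sum_{z\in\ep\Z^2}\sigma_z\delta_z$, periodic in $y$. Functions are identified with the measures of which they are densities, and functions of $x$ are regarded as functions on $\R^2$. The integral of $g$ against $V$ is $\la g,V\ra$, and $\la r\ra=(1+|r|^2)^{1/2}$.

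Fix a smooth radial function $J\ge0$, supported in the unit disc, with $J(0)>0$ and $\int J=1$. The local magnetization is $m=J*\sigma$. Each of its derivatives is bounded uniformly in $\ep$ and $\sigma$. Let $f(u)=\tanh\beta(u+b)$, and let $(\sigma_t:t\ge0)$ be the heat bath dynamics, with generator
\[
L_\ep\Phi(\sigma)=\sum_{z\in\Lambda_\ep}\frac12\Big\{1-\sigma_z\,f\big(m(z)-\ep^2J(0)\sigma_z\big)\Big\}\,\big[\Phi(\sigma^z)-\Phi(\sigma)\big].
\]
Here $\sigma^z$ is $\sigma$ with the spin at $z$ reversed.

We fix $\beta>1$ and any $b>0$ for which $f$ has three fixed points $m_-<m_*<m_+$. Then $m_-<0<m_+$ and $f'(m_\pm)<1$.

\subsection*{Traveling fronts}
The mesoscopic equation is $\partial_t\sigma=-\sigma+f(J*\sigma)$. By \cite{EM} (see also \cite{Chen}), there exist $c\in\R$ and a decreasing function $\bar m$ with
\[
c\,\bar m'-\bar m+J*f(\bar m)=0,\qquad \bar m(\mp\infty)=m_\pm ,
\]
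and $c$ has the sign of $\int_{m_-}^{m_+}(f(u)-u)\,du$. This integral vanishes at $b=0$ and its derivative in $b$ is $m_+-m_-$, so $c>0$. We normalize $\bar m(0)=0$. The equation shows that $\bar m$ is smooth with bounded derivatives. Set
\[
\phi(x)=\int_0^\infty e^{-t}f(\bar m(x+ct))\,dt,\qquad \be=-\phi' .
\]
Then $J*\phi=\bar m$ and $c\phi'-\phi+f(\bar m)=0$. By these relations and $J(0)>0$, the zero set of $\bar m'$ is open as well as closed. Hence $\bar m'<0$ and $\be>0$.

The linearization in the moving frame and its adjoint are
\[
\cL V=c\,\partial_xV-V+f'(\bar m)\,J*V,\qquad \cL^*K=-c\,\partial_xK-K+J*(f'(\bar m)K).
\]
We have $\cL\be=0$. By Lemma \ref{lA1}, there is a unique integrable $\psi=\psi(x)$ with $\cL^*\psi=0$ and $\int\psi\,\be\,dx=1$. It is a positive Schwartz function. Define the positive constants
\begin{equation}\label{const}
\begin{gathered}
\nu=\frac12\int_{\R^3}\psi(x)\,f'(\bar m(x))\,y^2J(x-x',y)\,\be(x')\,dx\,dx'\,dy,\\
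\varpi=2\int_\R\psi^2\,\{1-\phi\,f(\bar m)\}\,dx,\qquad \lambda=\frac c{2\nu}.
\end{gathered}
\end{equation}

\subsection*{Interface fluctuations}
Let $\T=\R/\Z$. Fix $H_0\colon\T\to\R$, H\"older continuous of every order less than $1/2$. At time zero the spins are independent, and the one at $(x,y)$ has mean $\phi(x-H_0(\ep^2y))$. With $m_t=J*\sigma_t$, the position of the interface is
\[
h(t,y)=\inf\{x\ge-\ep^{-5}:m_t(x,y)\le0\}\wedge\ep^{-5}.
\]
The truncation discards the droplets which nucleate very far away on the infinite cylinder.

Let $\cZ$ be the solution of the It\^o equation
\begin{equation}\label{she}
\partial_t\cZ=\nu\,\partial^2_\theta\cZ+\lambda\sqrt\varpi\,\cZ\,\xi\quad\text{on }\R_+\times\T,\qquad \cZ(0)=e^{\lambda H_0}.
\end{equation}
It is pathwise unique and continuous \cite{Walsh}, and strictly positive \cite{Mueller,GP}. The Cole--Hopf solution of \eqref{kpz} is $H=\lambda^{-1}\log\cZ$.

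\begin{theorem}\label{mt1}
There exist constants $c_\ep=c+O(\ep^2)$, independent of $H_0$, such that for every $T>0$ the field
\[
H_\ep(t,\theta)=h(\ep^{-4}t,\ep^{-2}\theta)-c_\ep\,\ep^{-4}t
\]
converges in law to $H$, uniformly on $[0,T]\times\T$.
\end{theorem}

The convergence means that there are continuous fields, converging in law to $H$ in $C([0,T]\times\T)$, whose uniform distance to $H_\ep$ tends to zero in probability.

\begin{theorem}\label{mt2}
Fix $T>0$ and $\kappa>0$. With probability tending to one,
\[
\big|\,m_t(x,y)-\bar m(x-h(t,y))\,\big|\le\ep^{1-\kappa}
\]
for all $t\le T\ep^{-4}$, $|x|\le\ep^{-5}$ and $y\in\R$.
\end{theorem}

From now on we fix $0<\kappa\le10^{-5}$, write
\[
a=\ep^{1-\kappa},
\]
and take $\ep$ small. Constants $C$ do not depend on $\ep$.

\section{Local functionals}\label{sec3}

In this section we expand the generator on smooth functionals of the spins near the front. All measures $V$ below have bounded total variation on unit discs. Let
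\[
|V|_r=\sup\big\{|\la g,V\ra|:\ \|g\|_{C^3}\le1,\ g\text{ supported in the unit disc around }r\big\}.
\]
Write $\tau_vV=V(\cdot+v,\cdot)$. If $\sigma$ is a configuration or a function bounded by one, then
\begin{equation}\label{shift}
|\tau_v\sigma-\sigma|_r\le C|v|,
\end{equation}
and likewise for translations in $y$.

\subsection*{Kernels}
For $p\in\{3,4,\infty\}$, let $\cK^p_n$ be the space of smooth symmetric functions $K$ of $\mathbf r=(r_1,\dots,r_n)$ such that
\[
\int|\partial^\alpha K(\mathbf r)|\,\la\mathbf r\ra^q\,d\mathbf r<\infty\qquad\text{for all }\alpha\text{ and all }q<p .
\]
The symbol $\|K\|$ stands for a sum of finitely many of these seminorms, which may change between occurrences. By the Sobolev inequality on unit cells, the integral may be replaced by the sum of the suprema over the cells. Hence these bounds survive restriction to a diagonal, and integration of one variable against a measure $V$. A partition of unity and a Fourier expansion in each cell give
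\begin{equation}\label{pair}
|\la K,V^{\otimes n}\ra|\le C\|K\|\,v^n\qquad\text{if }|V|_r\le v\la r\ra^s\text{ for all }r,\text{ with }0\le ns<p .
\end{equation}
We call $K$ \emph{null} if $\int K(r_1,\dots,r_n)\,\be(x_1)\,dr_1\equiv0$. The words \emph{even} and \emph{odd} refer to the simultaneous reflection of all the $y$ variables.

\subsection*{Covariant functionals}
Let $\cU$ be the convex set of signed measures $\sigma$ with total variation at most $10$ on each unit disc and $\|J*\sigma-\bar m\|_{C^1([-1,1]^2)}<\delta_0$. We take $\delta_0$ so small that $(J*\sigma)(\cdot,0)$ has its derivative bounded away from zero on $[-1,1]$, and has a zero $h(\sigma)\in(-1/2,1/2)$. Let
\[
\cU_\ep=\{\sigma\in\cU:\ |\sigma-\phi|_r\le2a\la r\ra^{1/2}\text{ for all }r\}.
\]

Denote by $\cC^p$ the class of bounded functions $\Phi\colon\cU\to\R$ with the following two properties.
\begin{itemize}
\item[(i)] $\Phi$ has directional derivatives of all orders, given by smooth kernels $D^n\Phi(\sigma)$, and
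\[
\int\sup_{\sigma\in\cU}|\partial^\alpha D^n\Phi(\sigma)(\mathbf r)|\,\la\mathbf r\ra^q\,d\mathbf r<\infty\qquad\text{for all }n\ge1,\ \alpha,\ q<p .
\]
\item[(ii)] $\Phi(\tau_v\sigma)=e^{-\lambda v}\Phi(\sigma)$ for small $v$. In infinitesimal form,
\begin{equation}\label{cov}
\la D\Phi(\sigma),\partial_x\sigma\ra=-\lambda\Phi(\sigma).
\end{equation}
\end{itemize}
We write $\|\Phi\|$ for $\sup|\Phi|$ plus finitely many of the seminorms in (i). The \emph{$n$-th kernel} of $\Phi$ is $D^n\Phi(\phi)/n!$. We say that $\Phi$ has \emph{order $n$} if $\Phi(\phi)$ and the kernels of index less than $n$ vanish; the $n$-th one may vanish too. The basic examples are
\[
[1](\sigma)=e^{\lambda h(\sigma)},\qquad [K](\sigma)=e^{\lambda h(\sigma)}\,\big\la K,(\tau_{h(\sigma)}\sigma-\phi)^{\otimes n}\big\ra,\quad K\in\cK_n^p .
\]

\begin{lemma}\label{l31}
\begin{itemize}
\item[(a)] $[1]\in\cC^\infty$. If $K\in\cK^p_n$, then $[K]\in\cC^p$ and $\|[K]\|\le C\|K\|$. If $K$ is null, then $[K]$ has order $n$ and its $n$-th kernel is $K$.
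\item[(b)] If $\Phi\in\cC^p$ has order $n\ge1$, its $n$-th kernel is null.
\item[(c)] If $\Phi\in\cC^3$ has order $n\le5$, then $|\Phi|\le C\|\Phi\|a^n$ on $\cU_\ep$.
\end{itemize}
\end{lemma}

\begin{proof}
By the implicit function theorem, the derivatives of $h(\sigma)$ have smooth kernels with a fixed compact support, and these are bounded on $\cU$ together with their derivatives. A derivative of $[K]$ is a finite sum of products of such kernels with a derivative of $K$, translated by $h(\sigma)$, in which some variables are integrated against $\tau_h\sigma$ or $\phi$. This gives (i). Property (ii) follows from $h(\tau_v\sigma)=h(\sigma)-v$. To first order in $\sigma-\phi$, the measure $\tau_h\sigma-\phi$ differs from $\sigma-\phi$ by a multiple of $\be$, which a null kernel annihilates. This proves (a).

For (b), put $\sigma=\phi+sV$ in \eqref{cov}, with $V\in C_c^\infty$, and compare the coefficients of $s^{n-1}$. For (c), use Taylor's formula on the segment from $\phi$ to $\sigma$, and \eqref{pair} with $s=1/2$.
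\end{proof}

\subsection*{The generator}
Define
\[
\cN\Phi(\sigma)=\la D\Phi(\sigma),\,c\,\partial_x\sigma-\sigma+f(J*\sigma)\ra,\qquad Y\Phi(\sigma)=\la D\Phi(\sigma),\partial_y\sigma\ra .
\]
These operators preserve (i), by the remarks preceding \eqref{pair}. They commute with translations, so they map $\cC^p$ continuously to itself. Both vector fields vanish at $\phi$. Hence, if $\Phi$ has order $n$ and $n$-th kernel $K$, then $\cN\Phi$ and $Y\Phi$ have order $n$, and their $n$-th kernels are
\begin{equation}\label{lead}
AK:=\sum_{i=1}^n\cL^*_iK\qquad\text{and}\qquad-\sum_{i=1}^n\partial_{y_i}K .
\end{equation}
Here $\cL_i^*$ acts on the variable $r_i$.

\begin{lemma}\label{l32}
There are continuous linear operators $\cJ_1,\cJ_2$ on each $\cC^p$, independent of $\ep$, such that
\[
L_\ep\Phi(\sigma)=(c\lambda+\cN+\ep^2\cJ_1+\ep^4\cJ_2)\Phi(\sigma)+O(\ep^6\|\Phi\|)
\]
for all $\Phi\in\cC^3$ and every translate $\sigma\in\cU_\ep$ of a configuration. The operator $\cJ_1$ preserves evenness and lowers the order by at most two.
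\end{lemma}

\begin{proof}
A flip at $z$ adds to $\sigma$ the mass $-2\ep^2\sigma_z$ at each periodic image of $z$. Expand $\Phi$ to third order in this increment. The remainders sum to $O(\ep^8\ep^{-2}\|\Phi\|)$. A term involving two distinct images evaluates a kernel at $|\mathbf r|\ge\ep^{-2}/2$. By (i) with $q=2$, such terms sum to $O(\ep^4\ep^{-2}\ep^4\|\Phi\|)$.

Expand also the rates in powers of $\ep^2$, and use $\sigma_z^2=1$. Up to $O(\ep^6\|\Phi\|)$, we obtain finitely many terms
\[
\ep^{2i}\cdot\ep^2\sum_z g(m(z))\,\sigma_z^{\,l}\,D^j\Phi(\sigma)(z,\dots,z),\qquad 0\le i\le2,\quad 1\le j\le i+1,\quad l\in\{0,1\},
\]
where $g$ is smooth and $z$ runs over the planar lattice. For $l=1$ the sum is an integral against $\sigma$. For $l=0$ it is a Lebesgue integral up to $O(\ep^6\|\Phi\|)$, by Poisson summation.

The terms with $i=0$ add up to $\la D\Phi,f(m)-\sigma\ra$, which equals $(c\lambda+\cN)\Phi$ by \eqref{cov}. Those with $i=1,2$ define $\cJ_i$. These operators preserve (i), and commute with translations and with the reflection. Finally, $\cJ_1$ involves at most two derivatives of $\Phi$.
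\end{proof}

\section{Boltzmann--Gibbs principle}\label{sec4}

The next result closes the equation for a corrected version of $e^{\lambda h}$.

\begin{theorem}\label{t41}
There exist constants $c_\ep=c+O(\ep^2)$, functionals $\Phi,\Psi,\Theta\in\cC^3$ depending on $\ep$, and a fixed Schwartz function $P$ with $\int P(x,y)\,dy=\lambda\psi(x)$, such that for all $\sigma\in\cU_\ep$,
\begin{gather}
|\Phi-1|+|\Psi-\nu|\le Ca,\qquad|\Theta|\le Ca^3,\label{bg1}\\
|D\Phi(\sigma)(r)-P(r)|\le\ep^{1/2}\la r\ra^{-9/4}.\label{bg2}
\end{gather}
If, moreover, $\sigma$ is a translate of a configuration, then
\begin{equation}\label{bg3}
\big|\,L_\ep\Phi-\lambda c_\ep\Phi-Y^2\Psi-Y\Theta\,\big|\le C\ep^{4+\kappa}.
\end{equation}
\end{theorem}

The proof uses the slow modes of Lemma \ref{lA1}. For small $k$, the function $\be_k(x)e^{iky}$ is an eigenfunction of $\cL$ with eigenvalue $-\omega(k)$. Both $\be_k$ and $\omega(k)$ are real, analytic and even in $k$, with $\be_0=\be$ and $\omega(k)=\nu k^2+O(k^4)$. The \emph{symbol} of $K\in\cK_n^\infty$ is the germ at $\mathbf k=0$ of
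\[
\widehat K(\mathbf k)=\int K(\mathbf r)\prod_{j=1}^n\be_{k_j}(x_j)\,e^{ik_jy_j}\,d\mathbf r .
\]
It is smooth and symmetric, and has the parity of $K$. If $K$ is null, it vanishes on the hyperplanes $k_j=0$, and is thus $k_1\cdots k_n$ times a smooth function. The two operators in \eqref{lead} multiply the symbol by $-\sum_j\omega(k_j)$ and by $i\sum_jk_j$.

We first solve the Poisson equations that will be needed.

\begin{lemma}\label{l42}
\begin{itemize}
\item[(a)] Let $q$ be a smooth symmetric germ, vanishing on the hyperplanes $k_j=0$, with $q(-\mathbf k)=\overline{q(\mathbf k)}$. It is the symbol of a null kernel in $\cK^\infty_n$, which is even or odd if $q$ is.
\item[(b)] Let $K\in\cK_n^\infty$ be null and even, with symbol vanishing to order $l\in\{6,\infty\}$ at the origin. There is a null even $K'\in\cK_n^{l-2}$ with $K+AK'=0$.
\item[(c)] Let $K\in\cK^4_1$ be null and even. There are null kernels $K',K''\in\cK_1^3$ with $K+AK'+\partial_yK''=0$.
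\item[(d)] Let $K\in\cK^3_n$ be null, $n\in\{2,4\}$, and $t\ge1$. There is a null $K'\in\cK_n^3$ with $\|K'\|\le Ct^7\|K\|$ and
\[
\big|\la K+AK',(\sigma-\phi)^{\otimes n}\ra\big|\le C\|K\|\,t^{-n/16}a^n\qquad\text{for all }\sigma\in\cU_\ep .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We use the decomposition $e^{t\cL^*}=\Pi_t+E_t$ of Proposition \ref{pA2}, and the notation of the Appendix. The operators $\Pi_t$ and $E_t$ preserve parity. They preserve null kernels because $e^{t\cL}\be=\Pi_t^*\be=\be$.

(a) Take the kernel whose Fourier transform in $(y_1,\dots,y_n)$ is $q(\mathbf k)\prod_j\psi_{k_j}(x_j)$ times a smooth radial cutoff with small support.

(b) Let $K'=\int_0^\infty e^{tA}K\,dt$, and expand $e^{tA}=(\Pi_t+E_t)^{\otimes n}$. The terms containing a factor $E_t$ decay exponentially in every seminorm. The Fourier transform of $\Pi_t^{\otimes n}K$ is
\[
\widehat K(\mathbf k)\prod_j\chi(k_j)\,e^{-\omega(k_j)t}\,\psi_{k_j}(x_j).
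\]
Suppose $\widehat K=O(|\mathbf k|^l)$ with $l$ finite. As a function of $\sqrt t\,\mathbf k$ and of the $x_j$, this is $t^{-l/2}$ times a family bounded in the Schwartz class for $t\ge1$. The seminorms of $\Pi_t^{\otimes n}K$ with weight $\la\mathbf r\ra^q$ are therefore $O(t^{(q-l)/2})$. This is integrable for $q<l-2$.

(c) Let $K'=\int_0^\infty E_tK\,dt$, so that $K+AK'=\Pi_0K$. Since $K$ is null, $\int\Pi_0K(x,y)\,dy=0$ for every $x$. Hence $K''=\int_y^\infty\Pi_0K\,dy'$ belongs to $\cK_1^3$. It is odd, and therefore null.

(d) Let $K'=\int_0^te^{sA}K\,ds$. Each of the at most four factors of $e^{sA}$ has norm $O((1+s)^{3/2})$, which gives the bound on $K'$. With $V=\sigma-\phi$, and since $K$ is null,
\[
\la K+AK',V^{\otimes n}\ra=\la e^{tA}K,V^{\otimes n}\ra=\big\la K,(e^{t\cL}V-\la G_t,V\ra\be)^{\otimes n}\big\ra .
\]
By Corollary \ref{cA3},
\[
|e^{t\cL}V-\la G_t,V\ra\be|_r\le Ca\min\{\la r\ra^{1/2},t^{-1/4}\la r\ra\}\le Ca\,t^{-1/16}\la r\ra^{5/8}.
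\]
As $5n/8<3$, we may apply \eqref{pair}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t41}]
Start from $\Phi=[1]$, $\Psi=\nu[1]$, $\Theta=0$, and consider the residual
\[
R=\cN\Phi-Y^2\Psi-Y\Theta .
\]
In Steps 1--3 we raise the order of $R$ by adding terms $[K]$, with $K$ null, to $\Phi$, $\Psi$ and $\Theta$. Throughout these steps $\Phi$, $\Psi$ and $R$ remain even, $\Phi(\phi)=1$ and $\Psi(\phi)=\nu$. By Lemma \ref{l31}(b), the leading kernel of $R$ is always null.

\smallskip\noindent\emph{Step 1: linear terms.}
Initially $R$ has order one. The symbol $q$ of its first kernel is $\nu k^2-\omega(k)$ times the symbol of $D[1](\phi)$, so $q=O(k^4)$. By Lemma \ref{l42}(a), we may add to $\Psi$ a term with symbol $-q/k^2$. The first kernel of $R$ then has zero symbol. By Lemma \ref{l42}(b), it is removed by adding a term to $\Phi$. Now $R\in\cC^\infty$ has order two.

\smallskip\noindent\emph{Step 2: quadratic terms.}
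Let $K$ be the second kernel of $R$. With $s=k_1+k_2$ and $d=k_1-k_2$, write $\widehat K=k_1k_2\,Q(s,d)$. As $K$ is symmetric and even, $Q$ is even in each variable. We claim that $Q(0,0)=0$.

Consider the tilted front $\phi_u=\phi\big((x-uy)/\sqrt{1+u^2}\big)$, which lies in $\cU$ for small $u$. Since $J$ is radial,
\[
-\phi_u+f(J*\phi_u)=-c\sqrt{1+u^2}\;\partial_x\phi_u .
\]
Moreover, translating $\phi_u$ by $v$ in $y$ gives $\tau_{-uv}\phi_u$. By covariance,
\[
R(\phi_u)=c\lambda\big(\sqrt{1+u^2}-1\big)\Phi(\phi_u)-\lambda^2u^2\,\Psi(\phi_u)=\Big(\frac{c\lambda}2-\nu\lambda^2\Big)u^2+O(u^3).
\]
The coefficient of $u^2$ is zero by \eqref{const}. On the other hand, $\phi_u-\phi=uy\,\be+O(u^2\la r\ra^2)$, and Taylor's formula gives $R(\phi_u)=u^2\la K,(y\be)^{\otimes2}\ra+O(u^3)$. As $\be_k$ is even in $k$, we get $Q(0,0)=-\la K,(y\be)^{\otimes2}\ra=0$, as claimed.

It follows that
\[
q'=k_1k_2\,\frac{Q(0,d)}{2\,\omega(d/2)}
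\]
is smooth. The function $\widehat K-\{\omega(k_1)+\omega(k_2)\}q'$ is $k_1k_2$ times a function which is even in $s$ and vanishes at $s=0$. It thus equals $-s^2q''$, with $q''$ smooth, symmetric, even and divisible by $k_1k_2$. Add to $\Phi$ a term with symbol $q'$, and to $\Psi$ a term with symbol $q''$. The second kernel of $R$ then has zero symbol, and Lemma \ref{l42}(b) removes it. Now $R\in\cC^\infty$ has order three.

\smallskip\noindent\emph{Step 3: cubic terms.}
The symbol of the third kernel is $k_1k_2k_3\,Q(\mathbf k)$, with $Q$ symmetric and odd. Hence $Q=\gamma\,(k_1+k_2+k_3)+O(|\mathbf k|^3)$ for some $\gamma\in\R$. Add to $\Theta$ a term with symbol $-i\gamma k_1k_2k_3$. The third kernel of $R$ then has symbol $O(|\mathbf k|^6)$, and Lemma \ref{l42}(b) removes it with a kernel in $\cK^4_3$.

We have obtained $\Phi_0,\Psi,\Theta_0\in\cC^4$, independent of $\ep$, such that $\Theta_0$ has order three and
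\[
R_4:=\cN\Phi_0-Y^2\Psi-Y\Theta_0
\]
has order four. Let $P=D\Phi_0(\phi)$. It was not changed after Step 1, so it is a Schwartz function. The first kernel of $R_4$ vanishes, that is, $\cL^*P=\partial_y^2D\Psi(\phi)$. Therefore $\int P\,dy$ is a multiple of $\psi$. By \eqref{cov}, $\la P,\be\ra=\lambda$, and so $\int P\,dy=\lambda\psi$.

\smallskip\noindent\emph{Step 4: the It\^o correction.}
Let $\mu_1=\cJ_1\Phi_0(\phi)$. The functional $(\cJ_1-\mu_1)\Phi_0\in\cC^4$ is even and has order one. By Lemma \ref{l42}(c), there are null kernels $K_1',K_1''\in\cK^3_1$ such that
\[
R_2:=(\cJ_1-\mu_1)\Phi_0+\cN[K_1']-Y[K_1'']
\]
has order two.

\smallskip\noindent\emph{Step 5: averaging the terms of size $\ep^4$.}
Let $t_1=\ep^{-20\kappa}$ and $t_2=\ep^{-1200\kappa}$. Lemma \ref{l42}(d), applied at time $t_1$ to the fourth kernel of $R_4$, gives a kernel $K_4'$. The functional $R_2+\cJ_1[K_4']$ has order two and seminorms $O(t_1^7)$. The same lemma, applied at time $t_2$ to its second kernel, gives $K_2'$. Set
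\[
\Phi=\Phi_0+[K_4']+\ep^2[K_1']+\ep^2[K_2'],\qquad\Theta=\Theta_0+\ep^2[K_1''].
\]
All seminorms involved are bounded by $C(t_1t_2)^7\le C\ep^{-1/10}$. Thus \eqref{bg1} follows from Lemma \ref{l31}(c) and $|h(\sigma)|\le Ca$. Property (i) for $D^2\Phi$, with $q=11/4$, yields
\[
|D\Phi(\sigma)(r)-D\Phi(\phi)(r)|\le C\ep^{-1/10}a\,\la r\ra^{-9/4}.
\]
Since $D\Phi(\phi)=P+\ep^2K_1'$, this proves \eqref{bg2}.

With $R_0=(\cJ_1-\mu_1)([K_1']+[K_2'])+\cJ_2\Phi$, we have the identity
\begin{align*}
&\big\{\cN+\ep^2(\cJ_1-\mu_1)+\ep^4\cJ_2\big\}\Phi-Y^2\Psi-Y\Theta\\
&\qquad=\big\{R_4+\cN[K_4']\big\}+\ep^2\big\{R_2+\cJ_1[K_4']+\cN[K_2']\big\}-\ep^2\mu_1[K_4']+\ep^4R_0 .
\end{align*}
On $\cU_\ep$, replace each of the two braces on the right by its leading Taylor term, drop $\ep^2\mu_1[K_4']$, and replace $R_0$ by $\mu_2\Phi$, where $\mu_2=R_0(\phi)$. The total cost is at most $C\ep^{-1/10}a^5$. By Lemma \ref{l42}(d), the two leading terms are bounded by
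\[
Ca^4t_1^{-1/4}+C\ep^2a^2\,t_1^7\,t_2^{-1/8}\le C\ep^{4+\kappa}.
\]
Define $c_\ep$ by $\lambda c_\ep=\lambda c+\ep^2\mu_1+\ep^4\mu_2$. Then \eqref{bg3} follows from Lemma \ref{l32}.
\end{proof}

\section{Stability of the front}\label{sec5}

In this section we show that, seen from any point of the interface, the process stays in $\cU_\ep$. Fix $T>0$ and $M>1+\sup|H_0|$. Constants may now depend on $T$, $M$ and $H_0$. We abbreviate ``with probability tending to one'' by w.h.p.

Let $\sigma_{t,y}=\sigma_t(\cdot+h(t,y),\cdot+y)$ and $X(t)=\ep^{-7}-t/\ep$. Points in this frame are written $r=(x,y')$. Set
\[
\alpha(t)=\sup_y\ \sup_{r:\,|x|\le X(t)}\ \la y'\ra^{-1/2}\,|\sigma_{t,y}-\phi|_r ,
\]
and let
\[
\ft=T\ep^{-4}\wedge\inf\big\{t:\ \alpha(t)\ge a\ \text{ or }\ \sup_y|h(t,y)-c_\ep t|\ge M\big\}.
\]

\begin{proposition}\label{p51}
W.h.p., $\alpha(t)\le a/2$ for all $t\le\ft$.
\end{proposition}

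Small transverse distances are handled by the linearized equation, and large ones by Theorem \ref{t41}. We begin with some remarks.

For $t<\ft$, the point $h(t,y)$ is the only zero of $m_t(\cdot,y)$ in $[-\ep^{-5},\ep^{-5}]$. It satisfies $|\partial_yh|\le Ca$, and one flip moves it by $O(\ep^2)$. For $|x|>X(t)$ we have trivially $|\sigma_{t,y}-\phi|_r\le C\le a\la r\ra^{1/2}$. Thus $\sigma_{t,y}$, and each measure obtained from it by one flip, belongs to $\cU_\ep$.

We use three standard facts.
\begin{itemize}
\item[(F1)] A martingale with predictable quadratic variation at most $v$ and jumps at most $j$ has $L^q$ norm at most $C_q(\sqrt v+j)$, for all $q\ge2$.
\item[(F2)] Suppose that a random measure $V$ satisfies $\|\la g,V\ra\|_{L^q}\le v$ for all smooth $g$ with $|g|\le1$ supported within distance $2$ of $r$. Then $|V|_r$ has $L^q$ norm at most $Cv$. Indeed, the Fourier coefficients of a $C^3$ function are $O(\la n\ra^{-3})$, which is summable over $\Z^2$.
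\item[(F3)] W.h.p., before time $T\ep^{-4}$ no two flips in $\{|x|\le3\ep^{-7}\}$ occur within time $\ep^{50}$ of each other. In view of \eqref{shift}, it suffices to estimate $h$ and $\sigma_{t,y}$ on a space-time grid of mesh $\ep^{50}$. A bound valid in every $L^q$ holds w.h.p.\ at polynomially many grid points simultaneously, after multiplication by $\ep^{-\kappa/4}$.
\end{itemize}
These facts, the independence of the initial spins and the regularity of $H_0$ show that w.h.p.
\begin{equation}\label{init}
|h(0,y)-H_0(\ep^2y)|\le\ep^{1-\kappa/2},\qquad|\sigma_{0,y}-\phi|_r\le\ep^{1-\kappa/2}\la y'\ra^{1/2}
\end{equation}
for all $y$ and all $r$ with $|x|\le2\ep^{-7}$. We condition on an initial configuration satisfying \eqref{init}.

\begin{lemma}\label{l52}
Let $\ell=\lceil\ep^{-24\kappa}\rceil$. W.h.p., for all $t\le\ft$, all $y$, and all $r$ with $|x|\le X(t)$,
\[
|\sigma_{t,y}-\phi|_r\le C\big\{\ep^{1-\kappa/2}\la y'\ra^{1/2}+a\,\ell^{-1/4}\la y'\ra\big\}.
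\]
\end{lemma}

\begin{proof}
Fix a grid point $y$ and grid times $s\le t\le s+\ell$. For $v\ge s$, let
\begin{gather*}
U_v=\sigma_v\big(\cdot+h(s,y)+c(v-s),\,\cdot+y\big)-\phi,\\
d_v=h(v,y)-h(s,y)-c(v-s).
\end{gather*}
By Duhamel's formula,
\begin{equation}\label{duh}
U_t=e^{(t-s)\cL}U_s+\int_s^te^{(t-v)\cL}(Q_v+\rho_v)\,dv+W .
\end{equation}
Here $Q_v=f(\bar m+J*U_v)-f(\bar m)-f'(\bar m)J*U_v$. The measure $\rho_v$ accounts for the lattice and for the self-interaction, and $|\rho_v|_r\le C\ep^2$. Finally, $\la g,W\ra=\int_s^t\la e^{(t-v)\cL^*}g,d\mathsf M_v\ra$, where $\mathsf M$ is the martingale part of the spins, seen in the moving frame.

\smallskip\noindent\emph{The noise.}
A martingale $\int\la g_v,d\mathsf M_v\ra$ has jumps at most $2\ep^2\sup|g_v|$ and predictable quadratic variation at most $4\ep^4\int\sum_zg_v(z)^2\,dv$. Let $\zeta=\int_s^t\la G_{t-v},d\mathsf M_v\ra$. By \eqref{A4} and (F1)--(F3), w.h.p.\ and for all choices of $s,t,y$,
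\[
|\zeta|\le a\ell,\qquad|W-\zeta\be|_r\le\ep^{1-\kappa/2}\la y'\ra^{1/2}\quad\text{for }|x|\le\ep^{-7}.
\]
By periodicity, the union bound only involves $|y'|\le\ep^{-2}$.

\smallskip\noindent\emph{The integral.}
Let $t\le\ft$, and suppose for the moment that $|d_v|\le\ep^{3/4}$ on $[s,t]$. By \eqref{shift}, $|Q_v|\le C|J*U_v|^2\le C\ep^{3/2}\la y'\ra$ on $\{|x|\le X(v)\}$. By Proposition \ref{pA2}, this part of $Q_v$ and $\rho_v$ contribute at most $C\ep^{3/2}\ell^2\la y'\ra$ to $|U_t|_r$. The rest of $Q_v$ is bounded, and is supported at distance $(t-v)/\ep$ from $\{|x|\le X(t)\}$. By \eqref{A2}, its contribution on that set is at most $C\int_0^\infty e^{Cv-v/\ep}dv\le C\ep$.

\smallskip\noindent\emph{The initial term.}
Cut $U_s$ smoothly at $|x|=X(s)$, or at $|x|=2\ep^{-7}$ if $s=0$. Apply Corollary \ref{cA3} to the inner part and \eqref{A2} to the outer part. Let $a_s=a$ for $s>0$ and $a_0=\ep^{1-\kappa/2}$. Adding the three contributions, we find a number $h_*$, with $|h_*|\le Ca\ell$, such that
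\begin{equation}\label{loc}
\begin{aligned}
|U_t-h_*\be|_r\le{}&C\ep^{1-\kappa/2}\la y'\ra^{1/2}+C\ep^{3/2}\ell^2\la y'\ra\\
&+Ca_s\min\big\{\la y'\ra^{1/2},(1+t-s)^{-1/4}\la y'\ra\big\}.
\end{aligned}
\end{equation}
This holds for $|x|\le\ep^{-6}$ in all cases, and for $|x|\le X(t)$ if $s=0$ or $t=s+\ell$.

Now $\phi+h_*\be=\tau_{-h_*}\phi+O(h_*^2)$ and $h_*^2\le\ep^{3/2}$. Hence $|d_t-h_*|$ is bounded by a constant times the right-hand side of \eqref{loc} at $y'=0$. In particular $|d_t|\le Ca\ell=o(\ep^{3/4})$. Since $d$ changes by $O(\ep^2)$ between grid times, the assumption on $d_v$ holds by induction on $t$.

To conclude, take $s=(t-\ell)\vee0$ in \eqref{loc} and translate by $d_t$, using \eqref{shift}.
\end{proof}

We turn to large distances. For $t\le\ft$, let
\[
Z(t,y)=e^{\lambda\{h(t,y)-c_\ep t\}}\,\Phi(\sigma_{t,y}).
\]
Associate fields to $\Psi$ and $\Theta$ in the same way. By covariance, jumps and $y$-derivatives of these fields can be computed with $h(t,y)$ frozen. In particular $Y$ acts on them as $\partial_y$. Theorem \ref{t41} then gives, up to time $\ft$,
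\begin{equation}\label{Zeq}
\begin{gathered}
dZ=\big\{\nu\,\partial_y^2Z+\partial_y^2B_2+\partial_yB_1+B_0\big\}\,dt+d\cM,\\
|B_2|\le Ca,\qquad|B_1|\le Ca^3,\qquad|B_0|\le C\ep^{4+\kappa},
\end{gathered}
\end{equation}
where $\cM(\cdot,y)$ is a martingale, which we stop at $\ft$. Moreover,
\begin{equation}\label{Zh}
Z=e^{\lambda(h-c_\ep t)}+O(a).
\end{equation}
Let $S_t$ be the heat semigroup of $\nu\partial_y^2$ on the circle of length $\ep^{-2}$, and let $I(t)=\int_0^tS_{t+1-s}\,d\cM_s$.

\begin{lemma}\label{l53}
For $t\le\ft$,
\[
Z(t)=S_{t+1}Z(0)+I(t)+B(t)+O(\ep^{1-3\kappa}),
\]
where $|B|\le C\ep^\kappa$ and $|\partial_yB|\le C\ep^{2+\kappa}$. For all $q\ge2$ and $t_1,t_2\le T\ep^{-4}$,
\[
\|I(t_1,y_1)-I(t_2,y_2)\|_{L^q}\le C_q\,\ep\,\big\{1+|y_1-y_2|^{1/2}+|t_1-t_2|^{1/4}\big\}.
\]
\end{lemma}

\begin{proof}
Write \eqref{Zeq} in mild form for $S_1Z(t)$. By \eqref{Zh} and $|\partial_yh|\le Ca$, this field differs from $Z(t)$ by $O(a)$. The kernel of $\partial_y^jS_t$ has $L^1$ norm $O(t^{-j/2})$. Hence $B_2$ contributes $O(a\log N)$ and $B_1$ contributes $O(a^3\ep^{-2})$. The term $B(t)=\int_0^tS_{t+1-s}B_0(s)\,ds$ obeys the stated bounds.

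By \eqref{bg2}, a flip at $z$ changes $Z(t,y)$ by
\begin{equation}\label{jump}
\nabla_zZ(y)=-2\ep^2\sigma_z\,e^{\lambda\{h(t,y)-c_\ep t\}}\sum_r\big\{P(r)+O(\ep^{1/2}\la r\ra^{-9/4})\big\},
\end{equation}
where $r$ runs over the periodic images of $z-(h(t,y),y)$. Thus $\sum_z|\nabla_zZ(y)|\le C$ and $\int|\nabla_zZ(y)|\,dy\le C\ep^2$. By the Schwarz inequality, for every function $g$ on the circle,
\[
\sum_z\Big(\int g\,\nabla_zZ\,dy\Big)^2\le C\ep^2\int g^2\,dy,\qquad\Big|\int g\,\nabla_zZ\,dy\Big|\le C\ep^2\sup|g| .
\]
The heat kernels defining $I(t_1,y_1)$ and $I(t_2,y_2)$ differ, in squared space-time $L^2$ norm, by at most $C\{|y_1-y_2|+|t_1-t_2|^{1/2}\}$. The moment bound now follows from (F1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p51}]
For $|y'|\le\ell^{1/4}$, the bound of Lemma \ref{l52} is at most $Ca(\ep^{\kappa/2}+\ell^{-1/8})\la y'\ra^{1/2}$.

Let $\ell^{1/4}\le|y'|\le\ep^{-2}$. By Lemma \ref{l53}, (F3), \eqref{init} and \eqref{Zh}, w.h.p.\ for all $t\le\ft$ and all $y$,
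\[
|h(t,y+y')-h(t,y)|\le C\ep^{1-\kappa/2}|y'|^{1/2}+C\ep^{1-3\kappa}\le C\ep^{1-\kappa/2}|y'|^{1/2}.
\]
By \eqref{shift},
\[
|\sigma_{t,y}-\phi|_{(x,y')}\le|\sigma_{t,y+y'}-\phi|_{(x,0)}+C\,|h(t,y+y')-h(t,y)| .
\]
Both terms are $o(a)\la y'\ra^{1/2}$. Larger values of $|y'|$ follow by periodicity.
\end{proof}

\section{Proof of Theorems \ref{mt1} and \ref{mt2}}\label{sec6}

Let $\ft_\ep=\ep^4\ft$ and $\cZ_\ep(t,\theta)=Z((\ep^{-4}t)\wedge\ft,\ep^{-2}\theta)$. For $F\in C^\infty(\T)$, let
\[
\cM^\ep_t(F)=\int_\T F(\theta)\,\cM(\ep^{-4}t,\ep^{-2}\theta)\,d\theta .
\]
By \eqref{Zeq},
\begin{equation}\label{mp}
\int_\T F\,\{\cZ_\ep(t)-\cZ_\ep(0)\}\,d\theta-\nu\int_0^{t\wedge\ft_\ep}\!\!\int_\T F''\cZ_\ep\,d\theta\,ds=\cM_t^\ep(F)+O(\ep^\kappa).
\end{equation}
We first compute the quadratic variation. As in \cite{FLS}, only the zero mode contributes.

\begin{lemma}\label{l61}
The martingale $\cM^\ep(F)$ has jumps $O(\ep^4)$. Its predictable quadratic variation at time $t\le T$ is
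\[
\lambda^2\varpi\int_0^{t\wedge\ft_\ep}\!\!\int_\T F^2\cZ_\ep^2\,d\theta\,ds+O(\ep^{1/2}).
\]
\end{lemma}

\begin{proof}
Let $z=(z_1,z_2)$, and integrate \eqref{jump} against $\ep^2F(\ep^2y)\,dy$. Since $P$ is a Schwartz function and $|\partial_yh|\le Ca$, we may freeze $h$ and $F$ at $y=z_2$ in the term containing $P$. As $\int P\,dy=\lambda\psi$, the jump of $\cM^\ep(F)$ equals
\[
-2\ep^4\sigma_z\big\{\lambda\,F(\ep^2z_2)\,Z(z_2)\,\psi(x)+O(\ep^{1/2}\la x\ra^{-5/4})\big\},\qquad x=z_1-h(z_2).
\]
Square, multiply by the flip rate, and sum over $z$. Per unit of macroscopic time, we obtain
\[
2\lambda^2\ep^4\sum_{z\in\Lambda_\ep}\{1-\sigma_zf(m(z))\}\,F(\ep^2z_2)^2\,Z(z_2)^2\,\psi(z_1-h(z_2))^2+O(\ep^{1/2}).
\]
Split this sum by a smooth partition of unity of unit scale in $z_2$, and freeze $F$, $Z$ and $h$ on each piece. Since $\sigma_{t,y}\in\cU_\ep$, we may then replace $m$ by $\bar m$ and $\sigma$ by $\phi$, both centered at $h$. The total error is $O(a)$, and the result follows from \eqref{const}.
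\end{proof}

\begin{proof}[Proof of Theorem \ref{mt1}]
Interpolate $I$ bilinearly between integer values of $(t,y)$, and pass to the macroscopic variables. By Lemma \ref{l53} and Kolmogorov's criterion, the resulting fields are tight in $C([0,T]\times\T)$. By the same lemma and (F3), $\cZ_\ep$ is within $o(1)$, in probability and in the uniform norm, of a tight family of continuous fields.

Let $(\cZ_*,\ft_*)$ be a limit point in law of $(\cZ_\ep,\ft_\ep)$. By \eqref{init}, $\cZ_*(0)=e^{\lambda H_0}$. All terms in \eqref{mp} are bounded, so we may pass to the limit there and in Lemma \ref{l61}. In the filtration generated by $(\cZ_*(t),t\wedge\ft_*)$, the process
\[
\int_\T F\,\{\cZ_*(t)-\cZ_*(0)\}\,d\theta-\nu\int_0^{t\wedge\ft_*}\!\!\int_\T F''\cZ_*\,d\theta\,ds
\]
is thus a continuous martingale with quadratic variation $\lambda^2\varpi\int_0^{t\wedge\ft_*}\!\int_\T F^2\cZ_*^2\,d\theta\,ds$. These martingales define an orthogonal martingale measure \cite{Walsh}. Divide it by $\lambda\sqrt\varpi\,\cZ_*$, which is bounded below, and continue it after $\ft_*$ by an independent white noise. This gives a white noise $\xi$ for which $\cZ_*$ solves \eqref{she} up to time $\ft_*$. By pathwise uniqueness, $\cZ_*(t)=\cZ(t\wedge\ft_*)$.

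By Proposition \ref{p51}, w.h.p.\ the event $\ft_\ep<T$ implies $\sup_\theta|H_\ep(\ft_\ep,\theta)|\ge M$. Together with \eqref{Zh}, this gives
\begin{equation}\label{stop}
\limsup_{\ep\to0}\ \mathbb P[\ft_\ep<T]\le\mathbb P\Big[\sup_{[0,T]\times\T}|H|\ge M\Big].
\end{equation}
The same bound holds for $\mathbb P[\ft_*<T]$. The right-hand side vanishes as $M\to\infty$, because $\cZ$ is continuous and positive. On the event $\ft_\ep=T$, we have $H_\ep=\lambda^{-1}\log\cZ_\ep+O(a)$ on $[0,T]\times\T$. The theorem follows by letting $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt2}]
By Proposition \ref{p51}, w.h.p.\ the difference in the statement is at most $C\ep^{1-\kappa}$ up to time $\ft$. It remains to apply \eqref{stop} and to recall that $\kappa$ may be taken arbitrarily small.
\end{proof}

\appendix

\section{The linearized equation}

We take Fourier transforms in $y$ and write $K_k(x)=\int K(x,y)e^{iky}dy$. The operator $\cL^*$ becomes
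\[
A_kg=-c\,g'-g+J_k*(f'(\bar m)\,g).
\]
The function $J_k$ is real, and is even and entire in $k$. For real $k$ it decays rapidly, with all its derivatives.

\begin{lemma}\label{lA1}
Consider $A_k$ on $L^1(\la x\ra^qdx)$, $q\ge0$. For $k$ near zero, $A_k$ has a simple eigenvalue $-\omega(k)$, with spectral projection $P_kg=\psi_k\int g\,\be_k\,dx$, and $e^{tA_k}(1-P_k)$ decays exponentially, uniformly in $k$. The functions $\omega(k)$, $\psi_k$ and $\be_k$ are analytic and even in $k$, and real for real $k$. Each $\psi_k$ is a Schwartz function and each $\be_k$ is bounded. Moreover,
\[
\be_0=\be,\qquad\psi_0=\psi>0,\qquad\omega(k)=\nu k^2+O(k^4).
\]
For real $k$ outside any neighborhood of zero, $e^{tA_k}$ decays exponentially, uniformly in $k$.
\end{lemma}

\begin{proof}
Let $k$ be real. As $f'(m_\pm)<1$, we may write $f'(\bar m)=p_0+p_1$, with $0\le p_0\le\sup p_0<1$ and $p_1$ compactly supported. Use the equivalent weight $\la\delta x\ra^q$ with $\delta$ small. With $p_0$ in place of $f'(\bar m)$, the semigroup decays exponentially. The operator $g\mapsto J_k*(p_1g)$ is compact. Hence $e^{tA_k}$ has essential spectral radius less than one \cite[Chapter V]{EN}, and it suffices to examine the eigenvalues.

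Suppose $A_kg=\mu g$, with $g\ne0$ and $\operatorname{Re}\mu\ge0$. The Dyson series gives $|e^{tA_k}g|\le e^{tA_0}|g|$. Integrate against $\be>0$, which is invariant under the adjoint of $e^{tA_0}$. We find that $\operatorname{Re}\mu=0$ and that the inequality is an equality. For $k\ne0$ this is impossible, since $|J_k|<J_0$ wherever $J_0>0$. For $k=0$, it shows that $|g|$ is invariant, hence positive, and that $g$ has constant phase. So $\mu=0$, and the eigenspace has dimension at most one.

Zero is indeed an eigenvalue of $A_0$, because $\be$ is a bounded null vector of the adjoint. It is algebraically simple because $\int\psi\,\be\,dx>0$.

The map $k\mapsto e^{A_k}$ is analytic in operator norm, and $\|J_k\|_{L^1}\to0$ as $|k|\to\infty$. Analytic perturbation theory and compactness give the spectral assertions, including the decay of $e^{tA_k}(1-P_k)$ for complex $k$ near zero. Eigenvalues outside the essential spectrum, and their projections, do not depend on $q$. The case $q=0$ shows that $\be_k$ is bounded. The eigenvalue equation then shows that $\psi_k$ is a Schwartz function. The formula for $\nu$ follows from $J_k=J_0-(k^2/2)\int y^2J\,dy+O(k^4)$.
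\end{proof}

Fix a smooth even cutoff $\chi$, equal to one near zero, with support so small that the lemma applies and $\omega(k)\ge\nu k^2/2$ there. Define an operator $\Pi_t$ and a function $G_t$ by
\begin{equation}\label{A1}
(\Pi_tK)_k=\chi(k)\,e^{-\omega(k)t}P_kK_k,\qquad(G_t)_k=\chi(k)\,e^{-\omega(k)t}\,\psi_k ,
\end{equation}
and let $E_t=e^{t\cL^*}-\Pi_t$.

\begin{proposition}\label{pA2}
Let $w=\la r\ra^q$ or $w=\la y\ra^q$, with $q\ge0$, and let $j\ge0$. There is $\gamma>0$ such that, as operators from $L^1(w)$ to $W^{j,1}(w)$,
\[
\|\Pi_t\|\le C(1+t)^{q/2},\qquad\|E_t-e^{-t}\tau_{-ct}\|\le Ce^{-\gamma t}.
\]
If $V$ has total variation at most one on unit discs, and vanishes within horizontal distance $R$ of $r$, then
\begin{equation}\label{A2}
|e^{t\cL}V|_r\le Ce^{Ct-R}.
\end{equation}
\end{proposition}

\begin{proof}
As a function of $\sqrt{1+t}\,k$, the multiplier of $\Pi_t$ is bounded in the Schwartz class, with values in the operators from $L^1(\la x\ra^q)$ to $W^{j,1}(\la x\ra^q)$. So $\Pi_t$ is a convolution in $y$ with a smooth operator-valued kernel, of bounded mass and rapidly decreasing on the scale $\sqrt{1+t}$. This gives the first bound.

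The multiplier of $E_t$ is $E_t(k)=\chi e^{tA_k}(1-P_k)+(1-\chi)e^{tA_k}$. It decays exponentially in $t$, uniformly in $k$. So do its derivatives in $k$, by Cauchy's formula for the first term and Duhamel's formula for the second. Furthermore,
\[
E_t(k)-e^{-t}\tau_{-ct}=-e^{-t}\tau_{-ct}\,\chi P_k+\int_0^te^{-(t-s)}\,\tau_{-c(t-s)}\,J_k*\big(f'(\bar m)E_s(k)\big)\,ds .
\]
The right-hand side is a Schwartz function of $k$ with values in the same operator space, and its seminorms decay exponentially. Fourier inversion gives the second bound.

Finally, as $J$ has compact support, the Dyson series shows that $e^{t\cL}$ increases the local total variation, weighted by $e^{\pm x}$, by a factor at most $Ce^{Ct}$. This gives \eqref{A2}.
\end{proof}

\begin{corollary}\label{cA3}
Let $w=\la r\ra$ or $w=\la y\ra$, and suppose $|V|_r\le v\,w^{1/2}$ for all $r$. Then $|\la G_t,V\ra|\le Cv(1+t)^{1/4}$, and
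\begin{equation}\label{A3}
\big|e^{t\cL}V-\la G_t,V\ra\be\big|_r\le Cv\min\big\{w^{1/2},(1+t)^{-1/4}w\big\}.
\end{equation}
Let $|g|\le1$ be supported within distance $2$ of $r=(x,y)$, and set $g_t=e^{t\cL^*}g-\la g,\be\ra G_t$. Then $g_t$ and $G_t$ are uniformly bounded and, with $z$ running over any translate of $\ep\Z^2$,
\begin{equation}\label{A4}
\int_0^\infty\ep^2\sum_zg_t(z)^2\,dt\le C\la y\ra,\qquad\ep^2\sum_zG_t(z)^2\le C .
\end{equation}
\end{corollary}

\begin{proof}
The claims on $G_t$ follow from \eqref{A1} by rescaling $k$. Write $g_t=E_tg+\tilde g_t$, where
\[
(\tilde g_t)_k=\{\widehat g(k)-\widehat g(0)\}\,\chi(k)\,e^{-\omega(k)t}\,\psi_k .
\]
Since $\be_k$ is bounded, the symbol $\widehat g(k)$ is $e^{iky}$ times a function whose derivatives are bounded uniformly in $r$.

To prove \eqref{A3} we must bound $\la g_t,V\ra$ when $\|g\|_{C^3}\le1$. By Proposition \ref{pA2}, $|\la E_tg,V\ra|\le Cv\,e^{-\gamma t}w^{1/2}$ for some $\gamma>0$. Suppose $\la y\ra\le\sqrt{1+t}$. As a function of $\sqrt{1+t}\,k$, the transform of $\tilde g_t$ is $\la y\ra/\sqrt{1+t}$ times a bounded Schwartz family. The norm of $\tilde g_t$ in $W^{j,1}(\la r\ra^{1/2})$ is thus at most $C\la y\ra(1+t)^{-1/4}$. If $\la y\ra>\sqrt{1+t}$, treat the terms $\widehat g(k)$ and $\widehat g(0)$ separately; each has norm at most $C\la y\ra^{1/2}$. This proves \eqref{A3}.

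In \eqref{A4}, the contribution of $E_tg$ is bounded, by Proposition \ref{pA2}. The lattice sum for $\tilde g_t$ is controlled by its squared $H^2$ norm. By Plancherel's theorem, its time integral is at most
\[
C\int_\R\frac{\min\{1,k^2\la y\ra^2\}}{k^2}\,dk\le C\la y\ra . \qedhere
\]
\end{proof}

\end{document}
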